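# Greenberg's conjecture at p = 2 holds for almost all real quadratic fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F$ be a totally real field and $F_\infty$ its cyclotomic $\mathbb Z_p$-extension. Greenberg [Gr] conjectured that the $p$-class groups of the layers of $F_\infty$ have bounded order. For abelian $F$ the $\mu$-invariant vanishes [FW], so the conjecture says that $\lambda_p(F)=0$. It is open for real quadratic fields, for every $p$. We prove its density-one form for $p=2$.

**Theorem.** *The number of real quadratic fields $F$ of discriminant at most $X$ with $\lambda_2(F)\neq0$ is*
$$O\big(X/(\log\log X)^{1/700}\big).$$
*In particular, Greenberg's conjecture at $p=2$ holds for 100% of real quadratic fields.*

The theorem is unconditional and places no restriction on the splitting of $2$.

**Previous results.** For $p=2$, Ozaki and Taya [OT] found the first non-trivial infinite families with $\lambda_2=0$. Many others followed, due to Fukuda–Komatsu, Mizusawa, Mouhib–Movahhedi, Kumakawa and others; see [AC, Sa] for the position in 2026. These families have few ramified primes, and hence density zero. Saito [Sa] recently gave the first infinite family with $F_\infty/F$ totally ramified and class group of 2-rank three. Pagani [Pa] verified the conjecture for $\mathbb Q(\sqrt d)$ with $d<10^4$. For $p=3$, a positive proportion is known [NH, Ta].

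To my knowledge, no positive proportion was known for $p=2$, and density one was not known for any $p$.

**Method.** Our setting resembles that of Coates, Li and Li [CLL]. If a tower is quadratic over a tower with trivial Iwasawa module, then its own module is controlled by finitely many inertia groups. Residue symbols and Nakayama's lemma can then decide the whole tower. In [CLL] there are two such inertia groups. We consider $\mathbb Q_\infty(\sqrt d)/\mathbb Q_\infty$, where their number is unbounded.

If $\lambda_2>0$, we obtain a non-zero solution of an overdetermined linear system at some value of the Iwasawa variable $T$. We show that the 2-adic digits of this system are random enough to exclude all values of $T$ at once.

The presentation in §2 is of Koch's type [Ko]. Arithmetic Milnor invariants are due to Morishita [Mo], and Mizusawa [Mi] applied Fox calculus to Iwasawa polynomials. Boxes of twists and differences over cubes come from Smith [Sm]. Proposition 6 is a multilinear relative of the trilinear sieve of Koymans and Smith [KS].

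**Analytic inputs.** Besides classical results on primes in progressions and the Turán–Kubilius inequality, we use the following. The constants $c,C>0$ are absolute.

**(A1)** ([Ju, Lemma 3]; see [KS, §1].) If $|a_m|,|b_n|\le1$, then
$$\sum_{m<H_1}\ \sum_{n<H_2,\ n\text{ odd}}a_mb_n\Big(\frac mn\Big)\ll H_1H_2(\log H_1H_2)^3\big(H_1^{-1/4}+H_2^{-1/4}\big).$$

**(A2)** ([TZ, Theorem 1.1].) If $E/\mathbb Q$ is Galois of degree $n$ and $x\ge(D_En^n)^C$, then $O(\mathrm{Li}(x)/n)$ primes up to $x$ split completely in $E$.

**(A3)** Let $E$ be a number field of degree $n$. Consider the non-trivial quadratic Hecke characters $\eta$ of $E$ with $\log(D_En^n\mathrm N\mathfrak f_\eta)\le\mathcal L$. All but at most one of them satisfy, for $\log x\ge C\mathcal L$,
$$\sum_{\mathrm N\mathfrak p\le x}\eta(\mathfrak p)\ll x\exp\Big(-c\min\big\{\mathcal L^{-1}\log x,\ \sqrt{n^{-1}\log x}\big\}\Big).$$
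This follows from [TZ, Theorem 1.4] unless $L(s,\eta)$ has a real zero above $1-c/\mathcal L$. Two such characters would give the zeta function of their compositum two real zeros near $1$, contrary to [St, Lemma 3].

**(A4)** ([HR].) If $g$ is multiplicative and $0\le g\le1$, then $\sum_{n\le x}g(n)\ll x\exp\sum_{p\le x}(g(p)-1)/p$.

## 2. A linear system

The fields $\mathbb Q(\sqrt d)$ and $\mathbb Q(\sqrt{2d})$ have the same $\mathbb Z_2$-extension. So it suffices to count odd squarefree $d=\ell_1\cdots\ell_r\le X$, with $\ell_1<\dots<\ell_r$.

Put
$$\Lambda=\mathbb Z_2[[T]],\quad \mathfrak m=(2,T),\quad \Omega=\mathbb F_2[[T]],\quad \Omega_n=\Omega/T^n,\quad \theta_\rho=(1+T)^\rho-1.$$
For $n$ a power of $2$, let $\mathbb Q^{(n)}\subset\mathbb Q_\infty$ be the layer of degree $n$.

### 2.1. A presentation

Let $\mathcal G$ be the Galois group of the maximal totally real pro-2 extension of $\mathbb Q$. For each odd prime $\ell$, fix an inertia generator $\tau_\ell$ and a Frobenius $\sigma_\ell$ with $\sigma_\ell\tau_\ell\sigma_\ell^{-1}=\tau_\ell^\ell$.

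A decomposition group $D_2$ at $2$ is generated by the images $\gamma,\omega,\varphi$ of three local elements. The first two lie in inertia and have cyclotomic characters $5$ and $-1$. The third is a Frobenius with cyclotomic character $1$. The character of $\mathbb Q(\sqrt\ell)$ takes the values $1,(-1/\ell),(2/\ell)$ on them.

For a finite set $S$ of odd primes, let $G_S$ be the maximal quotient of $\mathcal G$ unramified outside $S\cup\{2\}$. Let $\Phi_S$ be the free pro-2 group on $\gamma$ and the $\tau_\ell$, $\ell\in S$. These elements are dual to the Kummer classes of $2$ and the primes of $S$. So $\Phi_S\to G_S$ is onto, with kernel in the Frattini subgroup. **Fix once and for all** lifts of all $\sigma_\ell$, and of $\omega$ and $\varphi$, to $\varprojlim_S\Phi_S$.

**Lemma 1.** *$G_S$ is the quotient of $\Phi_S$ by the relations $\sigma_\ell\tau_\ell\sigma_\ell^{-1}=\tau_\ell^\ell$, $\ell\in S$.*

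*Proof.* Otherwise the relations hold in a non-split central extension $\hat G$ of $G_S$ by $\mathbb F_2$. Its class in $H^2(\mathbb Q,\mathbb F_2)$ vanishes at all odd primes and at infinity, so it vanishes by reciprocity. Hence $G_{\mathbb Q}\to G_S$ lifts to $\hat G$. After a quadratic twist the lift is real and unramified outside $S\cup\{2\}$. It then splits $\hat G$, a contradiction. ∎

Let $\Psi$ be a character of $G_S$ with values in a commutative pro-2 ring. A $\Psi$-cocycle $f$ on $\Phi_S$ can take arbitrary values on the generators. By Lemma 1, it descends to $G_S$ if and only if
$$(1-\Psi(\tau_\ell))f(\sigma_\ell)+\Psi(\sigma_\ell)f(\tau_\ell)=f(\tau_\ell^\ell)\qquad(\ell\in S).\tag{1}$$

Take the ring $\Lambda[\epsilon_\ell:\ell\in S]/((1+\epsilon_\ell)^2-1)$ and the character $\gamma\mapsto1+T$, $\tau_\ell\mapsto1+\epsilon_\ell$. Put $\tau_0=\gamma$. For $a\in S\cup\{0\}$, expand the cocycle that is $1$ on $\tau_a$ and $0$ on the other generators as
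$$g\longmapsto\sum_{J\subset S}\mu_J(a;g)\prod_{\ell\in J}\epsilon_\ell,\qquad\mu_J(a;g)\in\Lambda.\tag{2}$$
Setting the other $\epsilon_\ell$ to zero shows that $\mu_J(a;g)$ depends only on $J,a,g$, and not on $S$. We often write an index $i$ in place of the prime $\ell_i$.

**Lemma 2.** *Let $H=\mathrm{Gal}(E/\mathbb Q)$ be a finite abelian quotient of $\mathcal G$, and let $\iota$ be the involution $h\mapsto h^{-1}$ of $\mathbb F_2[H]$. Let $P,P'$ be disjoint finite sets of odd primes split completely in $E$. Let $f,f':\mathcal G\to\mathbb F_2[H]$ be cocycles with $f(\tau_\ell)=1_P(\ell)$ and $f'(\tau_\ell)=1_{P'}(\ell)$ for all odd $\ell$. Then*
$$\sum_{\ell\in P'}f(\sigma_\ell)+\sum_{\ell\in P}f'(\sigma_\ell)^\iota$$
*depends only on $f|_{D_2}$ and $f'|_{D_2}$. It is zero if $f|_{D_2}=0$.*

*Proof.* Form $f\cup f'$ using the invariant pairing $(u,u')\mapsto u\,u'^{\iota}$. The displayed terms are its local invariants at $P\cup P'$. At other odd primes both classes are inflated from $\hat{\mathbb Z}$, and at infinity both are trivial. So the sum equals the invariant at $2$. ∎

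### 2.2. A criterion

Let $\kappa$ be the character $\gamma\mapsto1+T$, $\tau_\ell\mapsto1$. The **level** of $\ell_b$ is $\rho_b=2^{\mathrm{ord}_2(\ell_b^2-1)-3}$, the number of primes of $\mathbb Q_\infty$ above it. Then
$$\kappa(\sigma_b)-1=u_b\theta_{\rho_b},\qquad u_b\equiv1\pmod{(2,T^{\rho_b})}.$$

Let $\chi$ be the character of $F=\mathbb Q(\sqrt d)$, let $\psi=\chi\kappa$, and let $S=\{\ell_1,\dots,\ell_r\}$. Putting every $\epsilon_\ell=-2$ in (2) gives the $\psi$-cocycles
$$\partial_a(g)=\sum_J(-2)^{|J|}\mu_J(a;g).\tag{3}$$
For $1\le b\le r$ and $0\le a\le r$, put
$$R_{ba}=\partial_a(\sigma_b)+\delta_{ab}\,\kappa(\sigma_b)\frac{\chi(\sigma_b)-1}2.$$

**Lemma 3.** *Suppose $\lambda_2(F)>0$. Then there are a finite extension $\mathcal K/\mathbb Q_2$, an element $T_0\ne0$ of its maximal ideal, and a cocycle $f:G_S\to\mathcal K(\psi|_{T=T_0})$ that vanishes on $D_2$ and is not a coboundary.*

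*Proof.* Let $\mathfrak X$ be the unramified Iwasawa module of $F_\infty$. The fields $\mathbb Q^{(n)}$ have odd class number, so $\mathrm{Gal}(F_\infty/\mathbb Q_\infty)$ acts on $\mathfrak X$ by $-1$. Hence for some $T_0$ there is a non-zero equivariant map $\mathfrak X\to\mathcal K(\psi)$. By inflation–restriction it extends to a cocycle $f$, which is not a coboundary.

Since $F$ has only one $\mathbb Z_2$-extension, $\mathfrak X/T\mathfrak X$ and $\mathfrak X[T]$ are finite. Thus $T_0\neq0$. The primes above $2$ are totally ramified in $F_\infty/F$, so their decomposition groups in $\mathfrak X$ lie in $\mathfrak X[T]$. Therefore $f|_{D_2}$ factors through an abelian group.

Subtract a coboundary so that $f(\gamma)=0$. Then $f(\gamma g)=f(g\gamma)$ gives $T_0f(g)=0$ for all $g\in D_2$. ∎

Put $x_a=f(\tau_a)$, so that $f=\sum_ax_a\partial_a$. At $T=T_0$, equation (1) becomes
$$u_b\theta_{\rho_b}x_b+2\sum_aR_{ba}x_a=0.\tag{4}$$

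### 2.3. Normalisation

Let $\nu$ be the valuation with $\nu(2)=1$. Let $\rho$ be the least power of $2$ with $\nu(\theta_\rho(T_0))\ge1$. Put $s=\theta_\rho/2$ and $t=2/\theta_{\rho/2}$, with $t=0$ if $\rho=1$. For $1\le b\le r$, put
$$(\alpha_b,\beta_b)=\begin{cases}(\theta_{\rho_b}/2,\ 1)&\text{if }\rho_b\ge\rho,\\ (1,\ 2/\theta_{\rho_b})&\text{if }\rho_b<\rho.\end{cases}$$
Since $\theta_{2n}=\theta_n(\theta_n+2)$, these are fixed polynomials in $T,s,t$. For $\rho>1$ we have $st=\theta_{\rho/2}+2$.

*Ordinary type $\rho$: $\nu(T_0)\le1$.* Put $(\alpha_0,\beta_0)=(1,0)$, $g_0=\varphi$ and $g_*=\omega$.

*Special type: $\nu(T_0)>1$, so $\rho=1$.* Fix an index $a_0\ge1$, to be specified in §3. Change $f$ by a coboundary so that $x_{a_0}=0$, and redefine $(\alpha_{a_0},\beta_{a_0})=(1,0)$. Now $f|_{D_2}$ is a multiple of $\psi-1$. Choose distinct $g_0,g_*\in\{\omega,\varphi,\omega\varphi\}$, depending only on $d\bmod 8$, with $\chi(g_*)=1$. Then $f(g_*)=0$.

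- If $\chi(g_0)=1$, then $f(g_0)=0$. Put $(\alpha_0,\beta_0)=(0,1)$.
- Otherwise $x_0+sf(g_0)=0$. Put $(\alpha_0,\beta_0)=(1,s)$.

In all cases set $R_{0a}=\partial_a(g_0)$, $R_{*a}=\partial_a(g_*)$ and $u_0=\beta_*=1$. The non-zero vector $x$ satisfies
$$u_i\alpha_ix_i+\beta_i\sum_{a=0}^rR_{ia}x_a=0\quad(0\le i\le r),\qquad\sum_{a=0}^rR_{*a}x_a=0.\tag{5}$$
We write this system as $\Theta x=0$. It has $r+2$ equations and $r+1$ unknowns.

Define $v,c\in\mathbb F_2^r$ by $(-1)^{v_b}=(-1/\ell_b)$ and $(-1)^{c_b}=(2/\ell_b)$. Thus $c$ is the indicator of level $1$. Modulo $\mathfrak m$, on the indices $1,\dots,r$, we have $(-1)^{R_{ba}}=(\ell_a/\ell_b)$ for $a\ne b$, and
$$R\mathbf 1=0,\qquad R+R^{\mathsf t}=vv^{\mathsf t}+\mathrm{diag}(v),\qquad R^{\mathsf t}\mathbf 1\in\langle v\rangle.\tag{6}$$
On these indices, column $0$ is $c$, and rows $0$ and $*$ form a basis of $\langle v,c\rangle$. In the ordinary types row $*$ is $v$.

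## 3. Boxes

Assume $X$ is large. Put
$$N=\log\log X,\qquad M=N^{0.01},\qquad K=\lfloor(\log_2N)/300\rfloor,$$
so that $2^{3K}\le M$. Let $\rho_0$ be the power of $2$ in $(N^{0.95}/2,N^{0.95}]$.

A prime, or its index, is **small** if the prime is at most $\exp(N^{10})$, and **large** otherwise. Let $d_0=\ell_1\cdots\ell_{r_0}$ be the small part of $d$.

Partition the large primes into intervals $(Y/(1+N^{-3}),Y]$. Given $d_0$, partition each interval into *cells* according to the level, the class modulo $8$, and the Legendre symbols with the primes of $d_0$. A **box** is a set
$$\{d_0\ell_{r_0+1}\cdots\ell_r:\ \ell_i\in P_i\},$$
where the $P_i$ are cells in distinct intervals, with upper ends $Y_i$. A large index is **low** if $\log\log Y_i\le N/3$, and **high** if $\log\log Y_i\ge2N/3$.

**Lemma 4.** *All but $O(XN^{-0.05})$ odd squarefree $d\le X$ lie in boxes with the following properties.*

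**(B1)** *$r\le2N$, $r_0\le(\log N)^2$ and $|P_i|\ge Y_ie^{-N^2}$.*

**(B2)** *For each $\rho\le2\rho_0$, each of the index sets $\{\rho_b=\rho,v_b=0\}$, $\{\rho_b=\rho,v_b=1\}$ and $\{\rho_b>\rho,v_b=1\}$ has $(1\pm0.01)N/(4\rho)$ elements. Level $\rho$ contains at least $N/(10\rho)$ low indices and at least $N/(10\rho)$ high indices.*

**(B3)** *For $2\le\rho\le2\rho_0$, every non-trivial linear combination of $v$ and the small columns of $R\bmod\mathfrak m$ is non-zero at $N/(20\rho)$ or more large indices of level $\rho$.*

**(B4)** *The indices of level $\ge\rho_0$ are large and number at most $N^{0.1}$. Their values of $\log\log Y_i$ differ pairwise by at least $N^{1/2}$.*

*Proof.* The bounds on $r$ and $r_0$ follow from Turán–Kubilius and from $\sum_{d\le X}2^{r_0}\ll XN^{10}$. Only $O(XN^{-2})$ integers have two prime factors in one interval. For each $d_0$ there are $e^{O(N)}$ cells, and $\sum1/d_0\ll N^{10}$. So cells violating (B1) contribute negligibly.

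Level $\rho$ means $\ell\equiv\pm(1+4\rho)\pmod{8\rho}$. Hence (B2) follows from Siegel–Walfisz and Turán–Kubilius.

For (B4), the mean number of prime factors of level $\ge\rho_0$ is $O(N/\rho_0)$. The mean number of small ones is $O(\log N/\rho_0)$, by Brun–Titchmarsh. The mean number of close pairs is $O(N^{3/2}/\rho_0^2)$. Apply Markov's inequality.

For (B3), fix $d_0$, $\rho\ge2$, and a positive or negative divisor $e\ne1$ of $d_0$. Let $\mathcal P$ be the set of primes of level $\rho$ in $[\exp(e^{N/2}),\sqrt X]$ with $(e/\ell)=-1$. The prime number theorem modulo $8\rho d_0$ gives
$$\sum_{\ell\in\mathcal P}1/\ell\ge(1-o(1))N/(8\rho).$$
An exceptional zero can only help here. Indeed, the only real characters in the indicator of level $\rho$ are $1$ and $(2/\cdot)$, both with positive coefficient. So every other real character has coefficient $\le0$ in the indicator of the residue classes defining $\mathcal P$.

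Apply (A4) with $g=1/2$ on $\mathcal P$ and $g=1$ on the other primes. The number of $d$ with small part $d_0$ and fewer than $N/(20\rho)$ factors in $\mathcal P$ is
$$\ll (X/d_0)\,2^{N/(20\rho)}e^{-(1-o(1))N/(16\rho)}\ll(X/d_0)\exp(-N^{0.04}).$$
Sum over $d_0$, $e$ and $\rho$. ∎

The boxes are disjoint, and those meeting $[1,X]$ lie in $[1,2X]$. **From now on fix such a box satisfying (B1)–(B4)**, with its uniform probability measure. Take $a_0$ to be a high index of level $1$. The polynomials $\alpha_i,\beta_i$ are constant on the box.

**Lemma 5.** *The symbols $(\ell_a/\ell_b)$, for large $a<b$, are independent and uniform up to total variation $\exp(-N^9)$.*

*Proof.* In a non-empty product of these symbols, fix all primes except one pair that occurs. By (A1) and (B1), the mean is at most $\exp(-N^{10}/5)$. There are at most $2^{r^2}$ such products. ∎

## 4. A multilinear estimate

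Let $\iota$ also denote the involution $1+T\mapsto(1+T)^{-1}$ of $\Omega$.

**Proposition 6.** *Let $I=J\cup\{a,b\}$ consist of $k+2$ distinct large indices, where $k\ge0$ and $2^k\le N$. Suppose that*
$$\log\log Y_b\ge\log\log Y_i+N^{1/2}\qquad(i\in I,\ i\ne b).$$
*Let $n\le\min(N,\rho_a,\rho_b)$ be a power of $2$. Let $\lambda,\lambda':\Omega_n\to\mathbb F_2$ be linear, with $\lambda+\lambda'\circ\iota\ne0$. For $i\in I$, let $h_i$ be a function on the box that is bounded by $1$ and does not depend on $\ell_i$. Then*
$$\Big|\mathbb E\ (-1)^{\lambda(\mu_J(a;\sigma_b))+\lambda'(\mu_J(b;\sigma_a))}\prod_{i\in I}h_i\Big|\le\exp(-N^8).$$

*Proof.* Fix the primes with index outside $I$.

*Colouring.* For $e\in\{a,b\}$, colour the tuple $((\ell_j)_{j\in J},\ell_e)$ by the symbols $(\ell_j/\ell_e)$ and by the images in $\Omega_n$ of
$$\mu_{J'}(e;g),\qquad J'\subset J,\quad g\in\{\omega,\varphi\}\cup\{\sigma_j:j\in J\}.$$
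There are at most $\exp(N^3)$ pairs of colours. At the cost of this factor, assume that $h_b$ is supported on one colour for $e=a$, and $h_a$ on one colour for $e=b$.

*Cauchy–Schwarz.* Apply Cauchy–Schwarz once for each $j\in J$. This removes $h_j$ and replaces $\ell_j$ by a pair $\ell_j,\ell_j'\in P_j$. The $2^k$-th power of the absolute value of the mean is at most the average, over these pairs, of
$$\mathcal B=\Big|\mathop{\mathbb E}_{\ell\in P_a,\ q\in P_b}u(\ell)u'(q)(-1)^{\Sigma(\ell,q)}\Big|.$$
Here $\Sigma$ is the sum of the original exponent over the $2^k$ vertices of the cube $\prod_j\{\ell_j,\ell_j'\}$. The weights $u,u'$ are bounded by $1$, and each vanishes unless all the vertices have the prescribed colour.

The pairs with some $\ell_j=\ell_j'$ have proportion at most $\exp(-N^{10}/2)$. For the others we show that $\mathcal B\le\exp(-N^{10}/4)$. This suffices, since $2^k\le N$.

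*Descent.* Let $E=\mathbb Q^{(n)}(\sqrt{\ell_j\ell_j'}:j\in J)$ and
$$A=\mathbb F_2[\mathrm{Gal}(E/\mathbb Q)]=\Omega_n[\epsilon_j:j\in J]/(\epsilon_j^2).$$
Both $\tau_{\ell_j}$ and $\tau_{\ell_j'}$ act on $A$ as $1+\epsilon_j$. Let $f_\ell$ be the $A$-valued cocycle on the free group that is $1$ on $\tau_\ell$ and $0$ on the other generators.

By (2), the coefficient of $\prod_{j\in J'}\epsilon_j$ in $f_\ell(g)$ is the sum of $\mu_{J'}(\ell;g)$ over the vertices of the $J'$-cube. Writing $[\,\cdot\,]$ for the coefficient of $\prod_{j\in J}\epsilon_j$, we get
$$\Sigma(\ell,q)=\lambda[f_\ell(\sigma_q)]+\lambda'[f_q(\sigma_\ell)].$$

Fix $\ell^\circ$ in the support of $u$. For $\ell$ in that support, put $f=f_\ell+f_{\ell^\circ}$. The colouring gives three facts:

- $\ell$ and $\ell^\circ$ split completely in $E$;
- $f(\sigma_{\ell_j})$ and $f(\sigma_{\ell_j'})$ lie in $\epsilon_jA$;
- $f(\gamma)=f(\omega)=f(\varphi)=0$.

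The first two verify (1). So $f$ is a Galois cocycle, and it vanishes on $D_2$. The same holds for $f'=f_q+f_{q^\circ}$, with $q,q^\circ$ in the support of $u'$. Lemma 2 gives
$$f(\sigma_q)+f(\sigma_{q^\circ})=\big(f'(\sigma_\ell)+f'(\sigma_{\ell^\circ})\big)^\iota.$$
Thus, up to a function of $\ell$ and a function of $q$,
$$\Sigma(\ell,q)=(\lambda+\lambda'\iota)[f(\sigma_q)].$$

Define a quadratic character of $G_E$ by $\eta_\ell(g)=(-1)^{(\lambda+\lambda'\iota)[f(g)]}$. It is unramified outside $2\ell\ell^\circ$. For $\ell\neq\ell^\circ$ it is ramified at some prime above $\ell$, because the values $f(g\tau_\ell g^{-1})$ run through $\mathrm{Gal}(E/\mathbb Q)$, which spans $A$. So the $\eta_\ell$ are pairwise distinct. Also, $\sigma_q$ is a Frobenius at a prime of $E$ of norm $q$, and this prime does not depend on $\ell$.

*The bilinear sum.* Cauchy–Schwarz in $q$, followed by positivity, gives
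$$\mathcal B^2\le\frac1{|P_b|}\mathop{\mathbb E}_{\ell,\ell'\in P_a}|u(\ell)u(\ell')|\ \Big|\sum_{Y_b/2<\mathrm N\mathfrak p\le Y_b}\eta_\ell\eta_{\ell'}(\mathfrak p)\Big|.$$
We have $[E:\mathbb Q]\le N^2$, and (A3) applies with $\mathcal L=N^3\max_{i\in I\setminus\{b\}}\log Y_i$. For each $\ell$, the inner sum is therefore $O(Y_b\exp(-N^{10}))$ for all but at most two $\ell'$. For those two it is at most $N^2Y_b$. By (B1), $\mathcal B^2\le\exp(-N^{10}/2)$. ∎

## 5. The system modulo $(2,T)$

In this section $R$ is reduced modulo $\mathfrak m$, and all types have $\rho\le\rho_0$. There are $O(\log N)$ such types.

A **module** of a given type is a finite $\mathbb F_2[s,t]/(st)$-module on which $t$ is nilpotent. If $\rho=1$, we require that $t=0$, and that $s$ be invertible (ordinary type) or nilpotent (special type). Apart from the index $0$, and $a_0$ in the special type, the coefficients are:

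| level of $b$ | $<\rho/2$ | $\rho/2$ | $\rho$ | $>\rho$ |
|---|---|---|---|---|
| $(\alpha_b,\beta_b)$ | $(1,0)$ | $(1,t)$ | $(s,1)$ | $(0,1)$ |

For every index, either $\beta_i=1$, or $\alpha_i=1$ and $\beta_i$ is nilpotent. So the substitution $x_i=\beta_iw_i$ identifies the solutions of (5) in a module $W$ with those of
$$\alpha_iw_i=\sum_aR_{ia}\beta_aw_a\quad(0\le i\le r),\qquad\sum_aR_{*a}\beta_aw_a=0.\tag{7}$$
The transpose of (5) is
$$\alpha_iy_i=\sum_{a\in\{0,\dots,r,*\}}R_{ai}\beta_ay_a\quad(0\le i\le r).\tag{8}$$
A solution is **generating** if its coordinates generate the module.

By Lemma 5 we may compute probabilities as if $R=R^\circ+\mathbf S$. Here $R^\circ$ is fixed and satisfies (6), and $\mathbf S$ is the Laplacian of a uniformly random graph on the set $\mathcal I$ of large indices. Equivalently, $\mathbf S$ is a uniformly random symmetric bilinear form on $\mathbb F_2^{\mathcal I}/\langle\mathbf 1\rangle$.

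We use the following fact twice.

**(F)** *Suppose the differences $z_a+z_b$ $(a,b\in\mathcal I)$ span a space $W$ of dimension $e$. Translate so that all $z_b\in W$. Then $\mathbf Sz$ is uniform on a subspace of $W^{\mathcal I}$ of codimension $e(e+1)/2$. Its annihilator consists of the vectors $(y+Bz_b)_b$, with $y\in W^*$ and $B:W\to W^*$ alternating.*

Indeed, $(y_b)$ lies in the annihilator exactly when $(y_a+y_b)(z_a+z_b)=0$ for all $a,b$. Normalise one pair $(y_b,z_b)$ to zero. The conditions become $y_a(z_a)=0$ and $y_a(z_b)=y_b(z_a)$, which give the stated form.

Fix $O(\log N)$ **test sets**, each of size at least $N^{0.04}$:

- the low indices of each level from $2$ to $2\rho_0$;
- the high indices of each of these levels;
- $3K$ disjoint sets of low indices of level $1$.

**Lemma 7.** *With probability $1-O(N^{-1})$ the following holds for all types. Let $w$ and $y$ be generating solutions of (7) and (8) in modules $W$ and $W'$. Suppose $\Xi=W\oplus W'$ has dimension at most $2M$, and put $\xi_b=(w_b,y_b)$. Then for every test set $\mathcal T$ and every linear surjection $\pi:\Xi\to\mathbb F_2^j$ with $j\le3K$, the values $\pi(\xi_b)$, $b\in\mathcal T$, cover $\mathbb F_2^j$.*

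*Proof.* Put $z_i=\beta_i\xi_i$, and let $\Pi$ be the projection onto $W'$. By (6), the equations at a large index $b$ combine to
$$\alpha_b\xi_b+v_b(\Pi z_b+p)+c_bp'+\sum_{a\text{ small}}R_{ba}(z_a+z_b)=\sum_{a\in\mathcal I}R_{ba}(z_a+z_b).\tag{9}$$
Here $p,p'\in\Xi$ do not depend on $b$, and $p'=0$ in the ordinary types. Since rows $0$ and $*$ form a basis of $\langle v,c\rangle$, the elements $z_0$ and $y_*$ are linear combinations of $p,p',z_1,\dots,z_r$ and their images under $\Pi$.

Let $z^\circ+\Xi_0$ be the affine span of the $z_b$, $b\in\mathcal I$. Fix the type, the modules, $z^\circ+\Xi_0$, $p$, $p'$, the small $z_a$, $\mathcal T$ and $\pi$. There are $2^{O(M^2)}$ choices.

The right side of (9) lies in $\Xi_0$. Let $A_b$ be the set of $\xi_b$ for which $\beta_b\xi_b\in z^\circ+\Xi_0$ and the left side of (9) lies in $\Xi_0$. It is empty or an affine subspace. Moreover $|A_b|\le|\Xi_0|$, because either $\beta_b=1$ or the left side has unipotent linear part. Call $b$ *full* if equality holds.

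By (F), a given $(\xi_b)_{b\in\mathcal I}$ satisfies (9) with probability at most $2^{O(M^2)}|\Xi_0|^{-|\mathcal I|}$. So the choices with more than $N^{0.04}$ non-full indices contribute at most $2^{O(M^2)-N^{0.04}}$ in total. For any other choice that comes from generating solutions, we claim that $\Xi_0=\Xi$.

At level $2\rho$ we have $\alpha_b=c_b=0$ and $\beta_b=1$. By (B3), the vectors $(v_b,(R_{ba})_{a\text{ small}})$ at the full indices of this level span $\mathbb F_2^{r_0+1}$. Hence, for all $z\in z^\circ+\Xi_0$ and all small $a$,
$$\Pi z+p\in\Xi_0,\qquad z_a+z\in\Xi_0.$$
So $\Pi\Xi_0\subset\Xi_0$, and for every large $b$,
$$A_b=\{\xi:\ \beta_b\xi\in z^\circ+\Xi_0,\ \ \alpha_b\xi+c_bp'\in\Xi_0\}.$$

Next we show that $z^\circ,p'\in\Xi_0$.

- In the special type, $z_{a_0}=0$ gives $z^\circ\in\Xi_0$. Another full index of level $1$ then gives $p'\in\Xi_0$.
- If $\rho>1$, a full index of level $\rho/2$ has $A_b=\Xi_0\ni0$. So $z^\circ\in\Xi_0$.
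- In the ordinary type with $\rho=1$, a full index of level $1$ gives $s(z^\circ+\Xi_0)\subset\Xi_0$. As $s$ is invertible, $z^\circ\in\Xi_0$.

Now fullness at levels $\rho$ and $\rho/2$ shows that $\Xi_0$ is stable under $s$ and $t$. It is also stable under $\Pi$, and it contains $p$, $p'$, all $z_i$ and $y_*$. By (7) and (8) it contains all $\alpha_i\xi_i$, hence all $\xi_i$. This proves the claim.

When $\Xi_0=\Xi$, the proportion of vectors in $\Xi^{\mathcal I}$ that miss a given value of $\pi$ on $\mathcal T$ is at most $(1-1/M)^{|\mathcal T|}\le\exp(-N^{0.03})$. This outweighs the factor $2^{O(M^2)}$. ∎

**Lemma 8.** *With probability $1-O(2^{-K/2}\log N)$, every module that has a generating solution of (7) has dimension at most $K$.*

*Proof.* Assume the conclusion of Lemma 7. Suppose $W$ has a generating solution and $\dim W>K$. Since $st=0$, one of $W/tW$ and $W/sW$ has dimension greater than $K/2$; when $\rho=1$, use the first. Every composition factor of a finite module over a commutative ring is also a quotient. So it suffices to exclude generating solutions in two kinds of module:

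1. modules with $s=0$ or $t=0$, of dimension in $(K/2,2M]$;
2. simple modules of dimension greater than $M$.

**Case 1.** Fix $W$ of dimension $f$. Say that $w$ has *full rank* if the differences of the $x_b=\beta_bw_b$, $b\in\mathcal I$, span $W$. By Lemma 7 with $W'=0$, generating solutions have full rank. So do all but a proportion $\exp(-N^{0.045})$ of all vectors $w$.

Detect the $r+2$ equations (7) by characters, and average over $\mathbf S$ using (F). The expected number of full-rank solutions is
$$2^{-f}\sum_{(y_i)}\ \mathbb E_w\,(-1)^{\sum_{i=0}^ry_i(\alpha_iw_i+(R^\circ x)_i)+y_*((R^\circ x)_*)}+O(\exp(-N^{0.04})).$$
Here $w$ is unrestricted, $y_b=y+Bx_b$ for large $b$, and the other $y_i\in W^*$ are arbitrary. The sum, over $y$, $B$ and those other $y_i$, has $2^{O(M^2)}$ terms.

Suppose $B\ne0$. The exponent is quadratic in the large coordinates of level $2\rho$, with polar form $(vv^{\mathsf t}+\mathrm{diag}(v))\otimes B$. This form has rank $\gg N^{0.05}$, so these terms are absorbed in the error.

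Suppose $B=0$. The exponent is linear in $w$, and contributes only if it vanishes identically. By (6), the coefficient of a large $w_a$ is $y\alpha_a+e_a\beta_a$, where
$$e_a=(\mathbf 1^{\mathsf t}R^\circ)_a\,y+\sum_{i\text{ small}}R_{ia}(y_i+y)+R_{0a}y_0+R_{*a}y_*$$
is a combination of $v$, $c$ and the small columns.

- In an ordinary type, the coefficient of $w_0$ gives $y_0=0$. Level $2\rho$ and (B3) then give $e_a=0$ for all large $a$. Level $1$, where $\alpha_a$ is invertible, gives $y=0$.
- In the special type, the index $a_0$ gives $y=0$. Then $e_a=0$ for all other large $a$.

On these indices $v$, $c$ and the small columns are independent, by (B3) and because $c$ vanishes on level $2$. So all $y_i$ vanish.

The expected number is therefore $2^{-f}+O(\exp(-N^{0.04}))$. There are at most $2^{f^2+1}$ module structures on $\mathbb F_2^f$ with $s=0$ or $t=0$. One solution produces $|\mathrm{GL}_f(\mathbb F_2)|\ge2^{f^2-2}$ pairs consisting of a structure and a solution. So Case 1 has probability $O(2^{-K/2})$ for each type.

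**Case 2.** Assume Case 1 does not occur. Now $W=\mathbb F_2(s)$ is a field of degree greater than $M$, the type is ordinary, and $t=0$.

Let $V\subset\mathbb F_2^r$ be the space of vectors supported on levels $\ge\rho$, and put $m=\dim V$. Restrict the rows and columns of $R$ to these levels. Let $C$ be the projection onto level $\rho$. Then
$$0\neq x\in V\otimes W,\qquad Rx=sCx,\qquad v^{\mathsf t}x=0.$$
The conjugates of $x$ span $U\otimes W$ for some subspace $U\subset V$. It satisfies $RU=CU$ and $v^{\mathsf t}U=0$.

The map $C$ is injective on $U$. Otherwise $R+s'C$ would have a kernel on $U\otimes\mathbb F_{2^K}$ for a generator $s'$ of that field, which is Case 1. So $R$ is also injective on $U$. As $s$ is an eigenvalue of $C^{-1}R$ on $U$, we have $f:=\dim U>M$.

Let $V_0\subset V$ consist of the vectors that are constant on $\mathcal I$. Then $\dim V_0\le r_0+1$. If $u\in U\cap V_0$, then $Ru$ vanishes on level $2\rho$, so (B3) and $R\mathbf 1=0$ force $u\in\langle\mathbf 1\rangle$. Hence $Ru=0$, and so $u=0$. Thus $U\cap V_0=0$.

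Put $U'=(CU)^\perp\subset V$, $V'=U'\cap V_0$ and $n=m-\dim V'-1$. The space $U$ is killed by $v^{\mathsf t}$, and by $y^{\mathsf t}R=y^{\mathsf t}R^\circ$ and $y^{\mathsf t}C$ for all $y\in V'$. These forms span a space of dimension at least $\dim V'+1$. This follows from (B3) if $\mathbf 1\notin V'$. If $\mathbf 1\in V'$, the form $\mathbf 1^{\mathsf t}C=c^{\mathsf t}$ supplies the one missing dimension. So $U$ lies in an $n$-dimensional space $V_1$ determined by $V'$.

Let $e$ be the dimension of the intersection of the images of $U$ and $U'$ in $V/V_0$. These images have dimensions $f$ and $n+1-f$. For fixed $U$, the condition $U'^{\mathsf t}RU=0$ on the symmetric form $\mathbf S$ therefore has probability at most
$$2^{-f(n+1-f)+e^2/2}.\tag{10}$$
For each $V'$ there are $O(2^{f(n-f)})$ spaces $U$. Those with $e\le\sqrt f$ contribute $O(2^{-f/2})$.

Suppose $e>\sqrt f$, and put $e'=e-2r_0-3$. Since $\dim(U\cap U')\ge e-r_0-1$, we can choose $U_0\subset U\cap U'$ of dimension $e'$ with $CU_0\cap V_1^\perp=0$. The forms $C$ and $R$ vanish on $U_0$. By (6), so does $\mathrm{diag}(v)$. Also $e'\le\frac12\mathrm{rank}\,C$, so each of the three sets in (B2) has at least $0.98e'$ elements.

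Take $e'$ random vectors in $\mathbb F_2^{n'}$, where $n'\ge0.98e'$. There are $O(2^{je'-j^2/2})$ alternating matrices of size $e'$ and rank $j$. By Fourier expansion, the pairwise inner products of the vectors take prescribed values with probability
$$\ll 2^{-e'(e'-1)/2}\sum_j2^{je'-j^2/2-n'j/2}\ll2^{-e'^2/3}.$$
Fix the coordinates in the second set of (B2), and apply this bound to the first and third sets. It follows that there are $O(2^{e'(m-e')-2e'^2/3})$ possible spaces $U_0$.

For each of them, there are $O(2^{(f-e')(n-e'-f)})$ spaces $U$ with $U_0\subset U\subset V_1\cap(CU_0)^\perp$. By (10), the contribution is
$$\ll2^{-f+e^2/2-2e'^2/3+(r_0+2)e'}\ll2^{-f},$$
because $e>N^{0.005}$ and $r_0\le(\log N)^2$.

Sum over $f>M$, over $e$, over the types, and over the at most $2^{(r_0+1)^2}$ spaces $V'$. The total is $O(N^{-1})$. ∎

Call $d$ **good** if the conclusions of Lemmas 7 and 8 hold. This depends only on $R\bmod\mathfrak m$.

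## 6. Excluding the types with $\rho\le\rho_0$

**Proposition 9.** *The probability that $d$ is good and that (5) has a non-zero solution at some $T_0$ with $\rho\le\rho_0$ is $O(2^{-K}\log N)$.*

*Proof.* Fix a type and an integer $D\ge1$. Put $L=\mathbb Z_2^D$ and $\bar L=L/2L$. Let $\mathcal M$ be the set of $T\in\mathrm{End}(L)$ such that:

- $T$ is nilpotent modulo $2$;
- the corresponding $s$ and $t$ are defined and lie in $\mathrm{End}(L)$;
- $W=L/(2,T)L$ is a module of the given type, of dimension at most $K$.

Since $\theta_\rho=2s$, the operator $T^\rho$ kills $\bar L$. So $\mathcal M$ is empty unless $D\le\rho K\le N$.

For $T\in\mathcal M$, let $Z_k(T)$ be the number of solutions of $\Theta x=0$ in $(L/2^kL)^{r+1}$ whose coordinates generate $L/2^kL$ over $\Lambda[s,t]$. By Nakayama's lemma, generation can be tested in $W$. Set $Z_k(T)=0$ if $d$ is not good.

**Step 1: a lower bound.** Suppose $d$ is good and (5) has a non-zero solution at $T_0$. Its coordinates generate a lattice over $\mathbb Z_2[T_0,s,t]$ in $\mathcal K$. By Lemma 8, a choice of basis gives some $D$, some $T\in\mathcal M$, and an exact generating solution $x$. We claim that, for all $k\ge1$ and Haar probability measure on $\mathrm{End}(L)$,
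$$\int_{\mathcal M}Z_k(T)\,dT\ge2^{-DK-2}.\tag{11}$$

The class of $T$ modulo $2^{k+1}$ determines $s$ and $t$ modulo $2^k$. For $t$, this follows from $2(\theta_{\rho/2}+2^{k+1}B)^{-1}=(1+2^ktB)^{-1}t$.

Let $\mathrm{GL}_D(\mathbb Z/2^{k+1})$ act on the pair $(T\bmod2^{k+1},\ x\bmod2^k)$. As $x$ generates, an element of the stabiliser has the form $1+2^kB$, with $B$ commuting with $T$ on $\bar L$. Since $\bar L$ has at most $K$ generators over $\Omega$, there are at most $2^{DK}$ such $B$. So the orbit has at least $2^{(k+1)D^2-2-DK}$ elements. This proves (11).

**Step 2: the first digit.** We claim that
$$Z_1(T)\le2^{DK}.\tag{12}$$
Let $d$ be good, and let $W_i=T^i\bar L/T^{i+1}\bar L$. Taken together, all solutions in $W_i$ form one solution in a power of $W_i$. By Lemma 8 it generates a module of dimension at most $K$. Each solution in $W_i$ is its image under a linear map from that module, so there are at most $|W_i|^K$ of them. Multiplying over $i$ gives (12).

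**Step 3: the later digits.** We claim that, for $1\le k\le3K$,
$$\mathbb E\,Z_{k+1}(T)=2^{-D}\,\mathbb E\,Z_k(T)+O(\exp(-N^7)).\tag{13}$$

For good $d$ we have $Z_{k+1}=\mathbb E_y\sum_xy(\Theta x)$. Here $x$ runs over generating vectors modulo $2^{k+1}$, and $y$ over characters of $(L/2^{k+1}L)^{r+2}$. Let $\bar y\in(\bar L^*)^{r+2}$ be the restriction of $y$ to multiples of $2^k$, written additively.

- The terms with $\bar y=0$ give $2^{-D}Z_k$.
- The terms with $\bar y\Theta\ne0$ cancel on summing over the last digit of $x$.
- The terms with $\Theta x\not\equiv0\pmod2$ cancel on summing over $y$ with $\bar y$ fixed.

Partition the box according to the images in $\Omega_\rho$ of all $u_b$ and of all $\mu_\emptyset(a;g)$ with $g\in\{\sigma_1,\dots,\sigma_r,g_0,g_*\}$. These data determine $\Theta\bmod2$, the values $\chi(\sigma_b)$, and whether $d$ is good. The indicator of each part is a product of functions of at most two primes.

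There are $\exp(O(N^3))$ parts and vectors $x$. So it suffices to prove
$$\big|\mathbb E\,1_{\mathcal E}\,y(\Theta x)\big|\le\exp(-N^8)\tag{14}$$
for a good part $\mathcal E$ on which $\Theta x\equiv0\pmod 2$ and $\bar y\Theta=0$, where $\bar y\ne0$.

*Choice of indices.* Let $\beta$ be the common value of $\beta_j$ at the low indices of level $1$. Then $T\beta$ equals $2$ or $2s$, so it kills $\bar L$. Choose $h$ maximal with $y'=T^h\bar y\ne0$, and put $y''=\beta\bar y$.

Both $y'$ and $y''$ are killed by $T$. So $(y',y'')$ is a generating solution of (8) in a submodule $W'$ of $W^*\oplus W^*$. Let $w$ be the solution of (7) in $W$ attached to $x$. Since $\dim(W\oplus W')\le3K$, Lemma 7 supplies:

- a set $J$ of $k$ low indices of level $1$ with $w_j=0$ and $y''_j=0$;
- a high index $b$ of level $2\rho$ with $y'_b\ne0$;
- a low index $a$ of level $2\rho$ with $y'_a=0$ and $y'_b(w_a)=1$.

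For $j\in J$ we have $x_j\in\beta T\bar L$ modulo $2$. Hence
$$x_j\equiv0\pmod2,\qquad\beta_j\bar y_j=0\qquad(j\in J).\tag{15}$$

*Cancellation.* Put $I=J\cup\{a,b\}$. By (3), on $\mathcal E$ the function $y(\Theta x)$ is a product of functions of one prime and of factors
$$y_i\big(\beta_i(-2)^{|J'|}\mu_{J'}(a';g_i)\,x_{a'}\big),\qquad|J'|\le k,$$
where $g_i=\sigma_i$ for $1\le i\le r$. Such a factor depends only on the primes indexed by $J'\cup\{a',i\}$.

It can involve all $k+2$ primes of $I$ only if $|J'|=k$ and $I=J'\sqcup\{a',i\}$. In that case it depends only on $\beta_i\bar y_i$ and $x_{a'}\bmod 2$. By (15) it is then trivial unless $\{a',i\}=\{a,b\}$.

Since $|I|\ge3$, the mean in (14) has the form in Proposition 6, with $n=\rho$ and
$$\lambda(\mu)=\bar y_b(\mu x_a),\qquad\lambda'(\mu)=\bar y_a(\mu x_b).$$
We have $\lambda(T^h)=y_b'(w_a)=1$. Also $\lambda'(\iota(T^h))=0$, because $y_a'=0$ and $\iota(T)$ is a unit times $T$. So Proposition 6 proves (14), and hence (13).

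**Conclusion.** By (12) and (13),
$$\mathbb E\,Z_{3K+1}(T)\le2^{-2DK}+O(\exp(-N^7)),$$
uniformly in $T$. By (11) and Markov's inequality, the given type and rank $D$ occur with probability $O(2^{-DK})$. Sum over $D$ and over the types. ∎

## 7. Excluding the types with $\rho>\rho_0$

For these types only a few primes matter, and we use a resultant.

**Lemma 10.** *Let $\mathcal A=G\sqcup H$ be a set of size $m$, with $g=|G|\ge1$. Put $(\alpha_a,\beta_a)=(\alpha,\beta)$ on $G$ and $(0,1)$ on $H$. Consider the system*
$$\alpha_bw_b+\sum_{a\in\mathcal A}R_{ba}\beta_aw_a=0\quad(b\in\mathcal A),\qquad\sum_{a\in\mathcal A}R_{*a}\beta_aw_a=0.\tag{16}$$
*There is a polynomial $\Delta$ over $\mathbb F_2$ in the $R_{ba}$ and $R_{*a}$, of degree at most $2m^2$, with the following properties.*

1. *Over a local $\mathbb F_2$-algebra, $\Delta=0$ whenever (16) has a solution in which $w$ and $(\alpha,\beta)$ each have a unit coordinate.*
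2. *$\Delta$ is homogeneous in the $R_{ba}$, $b\neq*$.*
3. *At a suitable $0$–$1$ matrix $(R_{ba})$ with zero diagonal, $\Delta$ is a power of a single $R_{*a}$.*

*Proof.* Let $\mathcal F_i$ be the space of forms of degree $i$ in $\alpha,\beta$. The transpose of (16) maps $\mathcal F_{g-1}^{m+1}$ to $\mathcal F_g^{G}\oplus\mathcal F_{g-1}^{H}$. Both spaces have dimension $g(m+1)$. Let $\Delta$ be the determinant of this map.

A solution as in (1) gives a functional that kills the image and has a unit coefficient. So $\Delta=0$.

The determinant is homogeneous in the $R_{*a}$. Rescaling $\beta$ shows that it is also homogeneous in all the variables together. This gives (2).

For (3), number $\mathcal A$ as $1,\dots,m$, with $H$ first. Let $R_{i,i+1}=1$, and let the other $R_{ba}$ be $0$. Over $\bar{\mathbb F}_2$, for each $(\alpha:\beta)\in\mathbb P^1$, the first $m$ equations force $w_2=\dots=w_m=0$.

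So if $R_{*1}\ne0$, the transposed map $\mathcal O^{m+1}\to\mathcal O(1)^g\oplus\mathcal O^{m-g}$ on $\mathbb P^1$ is onto. Its kernel is $\mathcal O(-g)$, whose twist by $g-1$ has no sections. Hence $\Delta\ne0$ whenever $R_{*1}\neq0$. By the Nullstellensatz, $\Delta$ is a power of $R_{*1}$. ∎

Let $j$ be the power of $2$ in $[\log_2N,2\log_2N)$. Call a large prime $\ell$ of level $\ge\rho_0$ **degenerate** if $\mu_\emptyset(\ell;\omega)$ and $\mu_\emptyset(\ell;\varphi)$ both vanish in $\Omega_j$.

**Lemma 11.** *Only $O(X/\rho_0)$ integers $d\le X$ have a degenerate prime factor.*

*Proof.* Let $\ell$ be degenerate. By (1), $\mu_\emptyset(\ell;\cdot)$ is a Galois cocycle with values in $\Omega_j=\mathbb F_2[\mathrm{Gal}(\mathbb Q^{(j)}/\mathbb Q)]$, and it vanishes on $D_2$.

Its coefficient at the identity gives a quadratic character of $\mathbb Q^{(j)}$. This character is trivial at $2$ and at infinity, and is ramified at exactly one prime $\mathfrak l$, which lies above $\ell$. By reciprocity, every unit of $\mathbb Q^{(j)}$ is a square modulo $\mathfrak l$.

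So $\ell$ splits completely in the Galois field obtained from $\mathbb Q^{(\rho_0)}$ by adjoining the square roots of these units. That field is unramified at all odd primes, and its degree lies between $\rho_02^{j-1}$ and $N^3$. Its discriminant is therefore $\exp(O(N^4))$. By (A2), the sum of $1/\ell$ over degenerate $\ell\le X$ is $O(N/(\rho_02^j))=O(1/\rho_0)$. ∎

**Proposition 12.** *The probability that $d$ has no degenerate prime factor and admits a cocycle as in Lemma 3 with $\rho>\rho_0$ is $O(N^{-1})$.*

*Proof.* **Reduction to (16).** Put $n=\rho_0/2$, and let $\mathfrak o$ be the ring of integers of $\mathcal K$. Scale $x$ so that it is integral and has a unit coordinate.

For $\rho'\le\rho$ we have $\nu(\theta_{\rho'})=\rho'\nu(T_0)$. Hence $\mathfrak o/T_0^n$ has characteristic $2$ and contains $\Omega_n$. In this ring $\alpha_b=0$ for $\rho_b>\rho$, and $\beta_b=0$ for $\rho_b<\rho/2$. Since $\nu(st)=(\rho/2)\nu(T_0)\ge 2n\,\nu(T_0)$, one of $s$ and $t$ vanishes as well.

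Take $\rho^*=\rho$ if $t=0$ in this ring, and $\rho^*=\rho/2$ otherwise. Then $x_b=0$ below level $\rho^*$. So the set $\mathcal A$ of indices of level $\ge\rho^*$ is non-empty, and $u_b=1$ on it. Let $G$ consist of the indices of least level in $\mathcal A$.

We obtain a solution of (16) as in Lemma 10(1). We may take $R_{*a}=\mu_\emptyset(a;g)$ for either $g=\omega$ or $g=\varphi$. Thus
$$\Delta=0\quad\text{in }\Omega_n.$$
By (B4), $m=|\mathcal A|\le N^{0.1}$, and there are at most $N^{0.1}$ possible sets $\mathcal A$. Fix one.

**Distribution of the entries.** Split the box according to the values in $\Omega_n$ of $\mu_\emptyset(a;g)$, for $a\in\mathcal A$ and $g\in\{\sigma_a,\omega,\varphi\}$. Each of these depends on one prime.

They determine each diagonal entry $R_{aa}$ up to adding $1$. We treat the $2^m$ possibilities separately. By non-degeneracy, we can choose $g\in\{\omega,\varphi\}$ so that the entry $R_{*a}$ in Lemma 10(3) has $T$-order less than $j$. By Lemma 2, the same data determine constants $e_{ab}$ with
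$$R_{ab}=R_{ba}^\iota+e_{ab}\qquad(a<b).$$

Apply Proposition 6 with $J=\emptyset$ and $\lambda'=0$, which (B4) permits. By Fourier inversion, the entries $R_{ba}\in\Omega_n$ with $a<b$ are uniform, mutually independent, and independent of the data above. The error in total variation is $2^{O(nm^2)}\exp(-N^8)$, which is negligible.

**Anti-concentration.** Lift the fixed data to $\Omega$. Put $\varpi=T+T^\iota=T^2/(1+T)$. Then $\iota$ fixes $\varpi$, and $\Omega=\mathbb F_2[[\varpi]]\oplus T\,\mathbb F_2[[\varpi]]$. So we may take
$$R_{ba}=\xi_{ab}+T\xi'_{ab},\qquad R_{ab}=\xi_{ab}+T^\iota\xi'_{ab}+e_{ab},$$
with independent Haar-random $\xi_{ab},\xi'_{ab}\in\mathbb F_2[[\varpi]]$.

Put $Q=2m^2$, and view $\Delta$ as a polynomial in the off-diagonal entries. By Lemma 10(2), its value at zero diagonal is one of its homogeneous components. By Lemma 10(3), it therefore has a coefficient of order at most $jQ$. The inverse of the substitution above has denominator $\varpi$. So, as a polynomial in the $\xi$ and $\xi'$, $\Delta$ has a coefficient of order at most $(j+2)Q$.

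Put $u=\lceil N^{0.2}\rceil$. Over an algebraic closure, a one-variable polynomial of degree at most $Q$ is a constant times a product of primitive linear factors. The order of the constant is the least order of a coefficient. At a random point of $\mathbb F_2[[\varpi]]$, each linear factor has order $\ge2u$ with probability at most $2^{-u}$.

Substitute the at most $m^2$ variables one at a time. Each substitution raises the least order of a coefficient by at most $2uQ$, except with probability $Q2^{-u}$. So, outside an event of probability $m^2Q2^{-u}$,
$$\mathrm{ord}_T\Delta\le(j+2)Q+2uQm^2=O(N^{0.6})<n.$$
Summing the failure probability over the $2^m$ diagonals and the choices of $\mathcal A$ gives $O(N^{-1})$. ∎

## 8. Proof of the theorem

Let $d\le X$ be odd and squarefree, with $\lambda_2(\mathbb Q(\sqrt d))>0$. By Lemma 3 and §2.3, the system (5) has a non-zero solution of some type.

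Lemmas 4 and 11 discard $O(XN^{-0.05})$ values of $d$. In each remaining box, Lemmas 7 and 8 and Propositions 9 and 12 bound the proportion of the other such $d$ by
$$O(2^{-K/2}\log N)=O(N^{-1/600}\log N).$$
The boxes are disjoint subsets of $[1,2X]$. So the total is $O(XN^{-1/700})$. ∎

## References

[AC] J. Ávila, F. Chnaras, *On the Iwasawa λ-invariant of the cyclotomic $\mathbb Z_2$-extension of a family of real quadratic fields in which 2 splits*, arXiv:2605.09111.

[CLL] J. Coates, J. Li, Y. Li, *Classical Iwasawa theory and infinite descent on a family of abelian varieties*, Selecta Math. 27 (2021).

[FW] B. Ferrero, L. Washington, *The Iwasawa invariant $\mu_p$ vanishes for abelian number fields*, Ann. of Math. 109 (1979).

[Gr] R. Greenberg, *On the Iwasawa invariants of totally real number fields*, Amer. J. Math. 98 (1976).

[HR] H. Halberstam, H.-E. Richert, *On a result of R. R. Hall*, J. Number Theory 11 (1979).

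[Ju] M. Jutila, *On mean values of Dirichlet polynomials with real characters*, Acta Arith. 27 (1975).

[Ko] H. Koch, *Galois Theory of p-Extensions*, Springer, 2002.

[KS] P. Koymans, A. Smith, *Sums of rational cubes and the 3-Selmer group*, arXiv:2405.09311.

[Mi] Y. Mizusawa, *On pro-p link groups of number fields*, arXiv:1707.00113.

[Mo] M. Morishita, *On certain analogies between knots and primes*, J. reine angew. Math. 550 (2002).

[NH] J. Nakagawa, K. Horie, *Elliptic curves with no rational points*, Proc. Amer. Math. Soc. 104 (1988).

[OT] M. Ozaki, H. Taya, *On the Iwasawa $\lambda_2$-invariants of certain families of real quadratic fields*, Manuscripta Math. 94 (1997).

[Pa] L. Pagani, *Greenberg's conjecture for real quadratic fields and the cyclotomic $\mathbb Z_2$-extensions*, Math. Comp. 91 (2022).

[Sa] Y. Saito, *On $\mathbb Z_2$-extensions of real quadratic fields with class group of 2-rank three*, arXiv:2609.23063.

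[Sm] A. Smith, *$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture*, arXiv:1702.02325.

[St] H. M. Stark, *Some effective cases of the Brauer–Siegel theorem*, Invent. Math. 23 (1974).

[Ta] H. Taya, *Iwasawa invariants and class numbers of quadratic fields for the prime 3*, Proc. Amer. Math. Soc. 128 (2000).

[TZ] J. Thorner, A. Zaman, *A unified and improved Chebotarev density theorem*, Algebra Number Theory 13 (2019), arXiv:1803.02823.
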